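\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bF}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\setminus}
\newcommand{\fin}{\mathrm{end}}

\begin{document}

\title[Induced removal in matroids]{Ackermann-type lower bounds for induced removal in matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The induced arithmetic removal lemma states that a set $M\subseteq\bF_2^n$ in which induced copies of a fixed set $N\subseteq\bF_2^s$ have density at most $\delta$ can be freed of them by changing $\eps2^n$ points. Its proof uses higher-order Fourier analysis and gives no reasonable bound on $\delta$. We show that no reasonable bound exists: for almost every $N$, the quantity $1/\delta$ must grow at least as fast as level $\lfloor s/20\rfloor$ of the Ackermann hierarchy at $1/\eps$. The same lower bound holds for the number of queries made by any property tester, even an adaptive one with two-sided error. In particular, no primitive recursive function bounds the cost of testing all locally characterised linear-invariant, or affine-invariant, properties of Boolean functions.
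\end{abstract}

\maketitle

\section{Introduction}

A removal lemma says that a large object with few copies of a fixed pattern is close to one with none. We ask how few the copies must be when the object is a subset of $\bF_2^n$. Liu, Luo, Nelson and Nomoto [\ref{llnn}] obtained stability and exact Tur\'an theorems in this setting from a statement of removal type, which rests on the higher-order regularity lemma of Bhattacharyya, Fischer, Hatami, Hatami and Lovett [\ref{bfhhl}]. That regularity lemma was developed in order to prove an \emph{induced} removal lemma, and the constants it produces are enormous. We show that for induced removal no other method can avoid enormous constants.

We use the terminology of [\ref{llnn}], in which a \emph{matroid} of \emph{dimension} $n$ is a subset of $\bF_2^n\del\{0\}$. Let $N$ be a matroid of dimension $s$. A \emph{copy} of $N$ in a set $M\subseteq\bF_2^n$ is an injective linear map $\psi\colon\bF_2^s\to\bF_2^n$ with $\psi^{-1}(M)=N$; thus all copies in this paper are induced. An \emph{affine copy} is an injective affine map with the same property. A matroid $M$ is \emph{$\eps$-far from avoiding $N$} if every matroid $M'\subseteq\bF_2^n$ with $|M\Delta M'|\le\eps2^n$ has a copy of $N$. A \emph{flat} is a coset of a linear subspace. A statement holds for \emph{almost every} matroid of dimension $s$ if the proportion of subsets of $\bF_2^s\del\{0\}$ satisfying it tends to $1$ as $s\to\infty$.

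The following theorem is due to Tidor and Zhao [\ref{tz}]. It was proved earlier for patterns of complexity one in [\ref{bgs}], and for affine copies in [\ref{bfhhl}].

\begin{theorem}[Induced removal lemma]\label{removal}
For every matroid $N$ of dimension $s$ and every $\eps>0$ there exists $\delta>0$ such that, for all sufficiently large $n$, each $n$-dimensional matroid that is $\eps$-far from avoiding $N$ has at least $\delta2^{sn}$ copies of $N$.
\end{theorem}

Write $\delta_N(\eps)$ for the supremum of the numbers $\delta\le1$ with this property. The proofs in [\ref{bfhhl},\ref{tz}] give no explicit bound on $\delta_N$. Arithmetic regularity is known to require tower-type bounds [\ref{green}], and hypergraph regularity to require Ackermann-type bounds [\ref{ms}], but such results say nothing about the corresponding removal lemmas. Indeed, Green's triangle removal lemma was first proved by regularity [\ref{green}] and is now known to hold with polynomial bounds [\ref{fl}], as is its analogue for longer cycles [\ref{fls}]. Polynomial lower bounds for triangles go back to Bhattacharyya and Xie [\ref{bx}]. We know of no superpolynomial lower bound in the literature for any finite family of patterns over $\bF_2$.

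Define the Ackermann hierarchy on the positive integers by
\[F_0(x)=x+1,\qquad F_{d+1}(x)=\underbrace{F_d(F_d(\cdots F_d}_{x\text{ times}}(x)\cdots)).\]
So $F_1(x)=2x$ and $F_2(x)=2^xx$, while $F_3$ is of tower type and $F_4$ is of wowzer type. Our first main result is that a typical matroid requires a level of this hierarchy that is linear in its dimension.

\begin{theorem}\label{main}
Almost every matroid $N$ of dimension $s$ satisfies
\[1/\delta_N(\eps)\ge F_{\lfloor s/20\rfloor}(\lceil1/\eps\rceil)\]
for all sufficiently small $\eps>0$.
\end{theorem}

Every primitive recursive function is eventually dominated by some $F_d$ (see [\ref{lw}]), so we obtain the following.

\begin{corollary}\label{notpr}
For every primitive recursive function $f$ there is a matroid $N$ such that $1/\delta_N(\eps)>f(\lceil1/\eps\rceil)$ for all sufficiently small $\eps$.
\end{corollary}

It matters here that a single matroid is excluded. When infinitely many patterns are excluded, arbitrarily bad bounds can arise just because the smallest pattern that appears is large, as was shown for graphs in [\ref{as}].

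Theorem~\ref{removal} implies that avoiding $N$ can be tested with a number of queries independent of $n$. Our second main result shows that no better algorithm escapes the bound above. An \emph{$\eps$-tester} for $N$ is a randomised algorithm that makes membership queries to a matroid $M$, accepts with probability at least $\frac23$ if $M$ has no copy of $N$, and rejects with probability at least $\frac23$ if $M$ is $\eps$-far from avoiding $N$. It may be adaptive, and may depend on $n$.

\begin{theorem}\label{testing}
For almost every matroid $N$ of dimension $s$, all sufficiently small $\eps>0$ and all sufficiently large $n$, every $\eps$-tester for $N$ in dimension $n$ makes more than $F_{\lfloor s/20\rfloor}(\lceil1/\eps\rceil)$ queries in the worst case.
\end{theorem}

The origin is the source of the main difficulty in [\ref{tz}], but it is not responsible for these bounds.

\begin{theorem}\label{affine}
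Theorems~\ref{main} and~\ref{testing} remain true if copies are replaced by affine copies, $2^{sn}$ is replaced by $2^{(s+1)n}$, and $M$ and $M'$ are allowed to be arbitrary subsets of $\bF_2^n$.
\end{theorem}

Thus, although every locally characterised affine-invariant property is testable [\ref{bfhhl}], no primitive recursive function of $1/\eps$ bounds the query complexity of all of them, even up to a factor depending on the property. We prove lower bounds only, and they concern induced copies; the argument gives nothing for the non-induced removal lemma of [\ref{ksv},\ref{shapira}].

The three theorems follow from Theorem~\ref{maintech}, which we state in the final section. The idea is as follows. A polynomial of low degree is determined exactly by any small perturbation of itself, so it can store information at individual points in a way that no cheap edit can erase. In Section~2 we build polynomials from which someone who knows the first $t$ blocks of coordinates can read off the next block, and can go on doing so from $t=h$ until $t=F_d(h)$. In Section~3 we give a fixed list of local rules that force this reading to take place. A contradiction appears only at the last step, on a set of density less than $2^{-F_d(h)}$, but to prevent the process from starting one must change a set of density $2^{-O(h)}$. In Section~4 we express all of the rules by excluding one matroid.

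Several ingredients have precedents. Local constraints that propagate, making a rare violation expensive to repair, were used to disprove polynomial removal for ordered binary matrices [\ref{openai}]; see also [\ref{wang}]. Self-correction of polynomials comes from [\ref{blr},\ref{akklr}]. The recursion in Lemma~\ref{address} imitates the one that arises when polynomial factors are regularised [\ref{gt}]. Colouring a vector by its first nonzero entry is the canonical colouring of [\ref{ftz}], and the use of a rigid pattern to control where its copies can lie is familiar from lower bounds for graphs [\ref{alon}].

\section{Addresses and Polynomials}

Write $[t]=\{1,\dotsc,t\}$. We first give each integer $t$ in a very long interval an `address' that can be told apart from all other addresses using only integers up to $t$.

\begin{lemma}\label{address}
For all integers $d\ge0$ and $h\ge1$ there are tuples $a(t)=(a_1(t),\dotsc,a_d(t))\in[t]^d$, for $h\le t<F_d(h)$, such that whenever $t'\ne t$ there is some $j$ with $a_j(t')\ne a_j(t)$ and $a_j(t')\le t$.
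\end{lemma}
\begin{proof}
If $d=0$, there is only one value of $t$. Suppose that the lemma holds for $d$. Let $h_0=h$ and $h_i=F_d(h_{i-1})$, so that $h_h=F_{d+1}(h)$. For $i\in[h]$ and $h_{i-1}\le t<h_i$, let $a(t)$ consist of $i$ followed by the tuple that the lemma gives to $t$ for the parameters $d$ and $h_{i-1}$. If $t$ and $t'$ lie in the same interval, we apply the inductive hypothesis. Otherwise their first entries differ, and both are at most $h\le t$.
\end{proof}

For the rest of this section and the next, fix integers $d,h\ge1$ and tuples as above, and set
\[T=F_d(h),\qquad b=3d+3,\qquad D=5d+4,\qquad r=D+1.\]
Let $J=[d]\times[3]$, and let $V$ be a vector space over $\bF_2$ of finite dimension greater than $bT$. We group the first $bT$ coordinates of $v\in V$ into $T$ \emph{blocks}, writing block $t$ as
\[(x_t(v),\omega_t(v))\in\bF_2^J\oplus\bF_2^3.\]
Let $W_t$ be the subspace on which the first $t$ blocks vanish. Let $E_t$ be the set of all $v$ such that $\omega_1(v)=\dots=\omega_t(v)=0$ and $(x_1(v),\dotsc,x_t(v))$ has at most one nonzero coordinate. Note that $E_t$ is a union of cosets of $W_t$ that are affinely independent in $V/W_t$, and that $E_{t+1}\subseteq E_t$.

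For $h\le t<T$ and $\nu=(j,l)\in J$, let $e_t^\nu\in E_t$ be the unit vector in coordinate $\nu$ of block $a_j(t)$. Let $e_t=\sum_{\nu\in J}e_t^\nu$. The next lemma stores an arbitrary sequence of sets in one polynomial, whose degree does not depend on $h$.

\begin{lemma}\label{read}
For $h\le t<T$, let $X_t\subseteq E_t$ be a union of cosets of $W_{t+1}$. There is a polynomial $P\colon V\to\bF_2$ of degree at most $D$ such that, for all such $t$ and all $v\in E_t$, we have $P(e_t+v)=1$ if and only if $v\in X_t$.
\end{lemma}
\begin{proof}
Fix a value of block $t+1$. Among the $v\in E_t$ with this value, membership of $X_t$ depends only on the coset $v+W_t$. These cosets are affinely independent, so membership is given by an affine function. Multiplying by the indicator of the chosen value and summing over all values, we get a polynomial $f_t$ of degree at most $b+1$ that agrees with $1_{X_t}$ on $E_t$.

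Let $\mu_t(v)$ be the product, over $j\in[d]$, of the majority of the three coordinates $(j,1),(j,2),(j,3)$ in block $a_j(t)$ of $v$. The majority of three bits is quadratic, so $\mu_t$ has degree at most $2d$. Let $v\in E_t$. Adding $v$ to $e_t$ changes at most one coordinate in the first $t$ blocks, so it changes no majority there. Hence $\mu_t(e_t+v)=1$. If $t'\ne t$, choose $j$ as in Lemma~\ref{address}. The $j$th triple used by $\mu_{t'}$ lies in the first $t$ blocks and is zero in $e_t$, so $\mu_{t'}(e_t+v)=0$. Therefore
\[P(v)=\sum_{h\le t<T}\mu_t(v)f_t(v+e_t)\]
has the required values, and its degree is at most $2d+b+1=D$.
\end{proof}

\section{Propagation}

It is convenient to work with several subsets of $V$ at once.

\begin{definition}
Let $I$ be a finite set of \emph{names}, one of which is $\top$. A \emph{system} in $V$ is a family $S=(S_i:i\in I)$ of subsets of $V$ with $S_\top=V$. A \emph{rule} is a map $\iota\colon\bF_2^r\to I$. The system \emph{obeys} $\iota$ if every affine map $\varphi\colon\bF_2^r\to V$ with $\varphi(p)\in S_{\iota(p)}$ for all $p\ne0$ also satisfies $\varphi(0)\in S_{\iota(0)}$.
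\end{definition}

Here $\varphi$ need not be injective. We will write rules as implications in which the premises and the conclusion concern the values of an affine map at \emph{distinct} points of a space of dimension at most $r$. Such an implication becomes a rule once we translate the conclusion to the origin and give the name $\top$ to every unused point of $\bF_2^r$.

We also need to record that our sets are locally simple. A subset $X$ of a $k$-dimensional flat $L$ is \emph{tame} if $1_X$ is a polynomial of degree at most $D$ on $L$, or if one of $X$ and $L\del X$ is a union of at most $(k+1)^2$ flats. Note that $\varnothing$ is tame, as is the complement of a tame set. A system $S$ is \emph{tame} if $\sigma^{-1}(S_i)$ is tame for every name $i$ and every affine map $\sigma$ from a flat to $V$.

\begin{lemma}\label{propagate}
There is a set $I$ of at most $100(d+1)$ names, and a set $\cR$ of rules including the constant rule $\top$, both depending only on $d$, such that the following holds with $\eta=2^{-bh-r-2}$. For each linear functional $g$ on $V$ there is a tame system $S^g$ in $V$ such that
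\begin{enumerate}[(i)]
\item one set of $S^g$ is $\ker g$, and the others do not depend on $g$;
\item if $g$ vanishes on $W_T$, then $S^g$ obeys $\cR$; and
\item if $g$ does not vanish on $W_T$, then no system $R$ that obeys $\cR$ satisfies $|R_i\Delta S_i^g|\le\eta|V|$ for all $i\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The sets.} A \emph{kind} is an element of $J\cup\{0,*,\fin\}$. For $h\le t\le T$ let $X_t^0=W_t$ and $X_t^*=E_t$. For $\nu\in J$ and $h\le t<T$ let
\[X_t^\nu=e_t^\nu+W_t,\qquad X_T^\nu=\varnothing,\qquad X_t^\fin=\varnothing,\qquad X_T^\fin=W_T.\]
Let $\Gamma=\bF_2^3\del\{0\}$. For $\gamma\in\bF_2^3$, let $\gamma_t\in V$ be the vector that has $\omega_t=\gamma$ and is zero elsewhere. For each kind $\kappa$ and each $\gamma\in\Gamma$, put
\[X_t^{\kappa,\gamma}=X_t^\kappa+\gamma_t,\qquad C_{\kappa,\gamma}=\bigcup_{t=h}^TX_t^{\kappa,\gamma}.\]
If $v\in X_t^{\kappa,\gamma}$, then the first nonzero term of $\omega_1(v),\omega_2(v),\dotsc$ occurs in position $t$ and equals $\gamma$. We call this term the \emph{leading digit} of $v$.

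For $h\le t<T$, the set $X_{t+1}^{\kappa,\gamma}$ is contained in $E_t$ and is a union of cosets of $W_{t+1}$. By Lemma~\ref{read} there are polynomials $P_{\kappa,\gamma}$ and $Q$ of degree at most $D$ such that, for $h\le t<T$ and $v\in E_t$,
\begin{align}
P_{\kappa,\gamma}(e_t+v)=1&\iff v\in X_{t+1}^{\kappa,\gamma},\label{eqP}\\
Q(e_t+v)=1&\iff\text{block $t+1$ of $v$ is zero}.\label{eqQ}
\end{align}
The system $S^g$ consists of $V$, $\ker g$ and $W_h$, the sets $X_h^{\kappa,\gamma}$ and $C_{\kappa,\gamma}$, and the two level sets of each of the polynomials $P_{\kappa,\gamma}$ and $Q$. Each set on this list has its own name, so there are $84(d+1)+5$ names, and (i) holds.

\emph{Tameness.} Let $\sigma\colon L\to V$ be affine, where $\dim L=k$. Only the sets $X_h^{\kappa,\gamma}$ and $C_{\kappa,\gamma}$ need comment. The image of $L$ in $V/W_t$ contains at most $k+1$ affinely independent points, so $\sigma^{-1}(X_t^{\kappa,\gamma})$ is a union of at most $k+1$ flats. Let $L_t$ be the preimage of $\{v:\omega_1(v)=\dots=\omega_{t-1}(v)=0\}$. These sets form a decreasing chain, and each is a flat or empty. If $\sigma^{-1}(X_t^{\kappa,\gamma})$ is nonempty then $L_{t+1}\ne L_t$, which happens for at most $k+1$ values of $t$. So $S^g$ is tame.

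\emph{The rules.} Apart from the constant rule, $\cR$ consists of the following. Each set stands for its name, and `$P(v)=c$' means that $v$ lies in the corresponding level set.
\begin{enumerate}[(R1)]
\item For each of our polynomials $P$ and each family of bits $(c_p:p\in\bF_2^r)$ with sum zero: if $\varphi$ is affine and $P(\varphi(p))=c_p$ for all $p\ne0$, then $P(\varphi(0))=c_0$.
\item For all $\kappa,\gamma$: if $w,w'\in W_h$ and $v+w+w'\in X_h^{\kappa,\gamma}$, then $v\in C_{\kappa,\gamma}$.
\item For all $\kappa,\gamma$: let $\ell\colon\bF_2^3\to V$ be linear, let $o$, $w$ and $w_\nu$ $(\nu\in J)$ be vectors, and write $u=o+\sum_{\nu\in J}w_\nu$. Suppose, for all $\beta\in\Gamma$ and $\nu\in J$, that
\begin{enumerate}[(a)]
\item $o+\ell(\beta)\in C_{0,\beta}$;
\item $o+\ell(\beta)+w_\nu\in C_{\nu,\beta}$ and $o+\ell(\beta)+w\in C_{*,\beta}$;
\item $Q(u)=1$, $Q(u+w_\nu)=1$ and $P_{\kappa,\gamma}(u+w)=1$.
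\end{enumerate}
Then $o+w\in C_{\kappa,\gamma}$.
\item For all $\gamma$: if $w,w'\in C_{\fin,\gamma}$ and $v\in\ker g$, then $v+w+w'\in\ker g$.
\end{enumerate}
Rules (R2) and (R4) concern the four points of an affine plane. Rule (R3) concerns the affine map
\[(\beta,(\xi_\nu),\xi)\mapsto o+\ell(\beta)+\textstyle\sum_\nu\xi_\nu w_\nu+\xi w\]
on a space of dimension $3d+4\le r$, and its premises and conclusion are at distinct points of that space.

\emph{Proof of (ii).} Rule (R1) holds because a polynomial of degree less than $r$ sums to zero over $\bF_2^r$. Rule (R2) holds because $X_h^{\kappa,\gamma}$ is a union of cosets of $W_h$, and (R4) holds because $w+w'\in W_T$.

Suppose that the premises of (R3) hold. By (a), for each $\beta\in\Gamma$ there is some $t(\beta)\ge h$ with $o+\ell(\beta)\in\beta_{t(\beta)}+W_{t(\beta)}$. Let $\Pi\subseteq\Gamma$ be a $2$-dimensional flat, and let $t$ be the least value of $t(\beta)$ on $\Pi$. The four vectors $o+\ell(\beta)$ with $\beta\in\Pi$ sum to zero. Applying $\omega_t$, we see that the elements $\beta\in\Pi$ with $t(\beta)=t$ sum to zero. No proper nonempty subset of $\Pi$ has sum zero, so $t(\beta)$ is constant on $\Pi$. Any two elements of $\Gamma$ lie in such a flat. Hence there is a single $t$ with
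\[o+\ell(\beta)\in\beta_t+W_t\quad\text{for all }\beta\in\Gamma.\]
Adding this over three elements of $\Gamma$ with sum zero gives $o\in W_t$.

We claim that if $o+\ell(\beta)+v\in C_{\kappa',\beta}$ for all $\beta\in\Gamma$, then $v\in X_t^{\kappa'}$. If $\omega_i(v)\ne0$ for some $i<t$, then these seven vectors have the same leading digit, which is impossible. If $\omega_t(v)=\beta'\ne0$, then for $\beta\ne\beta'$ the leading digit is $\beta+\beta'\ne\beta$, which is also impossible. So all seven leading digits are in position $t$. Thus $o+\ell(\beta)+v\in X_t^{\kappa'}+\beta_t$, and the claim follows.

By (b) and the claim, we have $t<T$ and $w_\nu\in e_t^\nu+W_t$ and $w\in E_t$. In particular $u\in e_t+W_t$. By (c) and \eqref{eqQ} we get first $u\in e_t+W_{t+1}$, and then $w_\nu\in e_t^\nu+W_{t+1}$ for all $\nu$. Hence $o\in W_{t+1}$. Finally \eqref{eqP} gives $u+e_t+w\in X_{t+1}^{\kappa,\gamma}$. This vector is congruent to $o+w$ modulo $W_{t+1}$, so $o+w\in C_{\kappa,\gamma}$, as required.

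\emph{Proof of (iii).} Suppose that $R$ obeys $\cR$ and that $|R_i\Delta S_i^g|\le\eta|V|$ for all $i$. For a set $X$ on our list, write $R[X]$ for the set of $R$ with the same name.

Let $P$ be one of our polynomials and let $v\in V$. Choose a uniformly random affine map $\varphi\colon\bF_2^r\to V$ with $\varphi(0)=v$, and let $c_p=P(\varphi(p))$. For $p\ne0$ the point $\varphi(p)$ is uniform in $V$, so it lies outside $R[P^{-1}(c_p)]$ with probability at most $2\eta$. As $2^{r+1}\eta<1$, some $\varphi$ satisfies all the premises of (R1) in $R$. Therefore
\begin{equation}\label{exact}
P^{-1}(c)\subseteq R[P^{-1}(c)]\quad\text{for }c\in\bF_2.
\end{equation}

We now show by induction on $t$ that $X_t^{\kappa,\gamma}\subseteq R[C_{\kappa,\gamma}]$ for all $\kappa$ and $\gamma$. For $v\in X_h^{\kappa,\gamma}$, choose $w,w'\in W_h$ independently and uniformly. Each of $w$, $w'$ and $v+w+w'$ is uniform in a coset of $W_h$, so some premise of (R2) fails in $R$ with probability at most $3\eta2^{bh}<1$. This gives the case $t=h$.

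Suppose that the statement holds for some $t<T$, and let $v\in X_{t+1}^{\kappa,\gamma}\subseteq E_t$. Apply (R3) with
\[o=0,\qquad\ell(\beta)=\beta_t,\qquad w_\nu=e_t^\nu,\qquad w=v.\]
Premises (a) and (b) hold in $R$ by the inductive hypothesis. Since $u=e_t$, premise (c) holds in $R$ by \eqref{eqP}, \eqref{eqQ} and \eqref{exact}. So $v\in R[C_{\kappa,\gamma}]$, completing the induction.

In particular $\gamma_T+W_T\subseteq R[C_{\fin,\gamma}]$. Choose $w_0\in W_T$ with $g(w_0)=1$. By (R4), the set $R[\ker g]$ is invariant under translation by $w_0$. But $\ker g$ contains exactly one element of each pair $\{v,v+w_0\}$. So the two sets differ in $|V|/2>\eta|V|$ points, a contradiction.
\end{proof}

\section{Generic Matroids}

From now on $s$ is large and $d=\lfloor s/20\rfloor+1$. Let $I$ and $\cR$ be given by Lemma~\ref{propagate}, and let $c=\lceil\log_2(2|I|)\rceil$. Since $D$ and $r$ are $s/4+O(1)$ and $c=O(\log s)$, we may assume that
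\[d\ge3,\qquad D<s/3,\qquad r+c+4\le s/3.\]
Write $Y=\bF_2^s$.

\begin{definition}
A matroid $N\subseteq Y$ is \emph{generic} if
\begin{enumerate}[(G1)]
\item for every flat $L$ of dimension at least $2s/3$, the set $N\cap L$ is not tame in $L$, and
\item for every affine map $A\colon Y\to Y$ other than the identity, more than $2^s/16$ points $y$ satisfy $1_N(y)\ne1_N(Ay)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{generic}
Almost every matroid of dimension $s$ is generic.
\end{lemma}
\begin{proof}
Let $N$ be a uniformly random subset of $Y$. It is a matroid with probability $\frac12$, so it suffices to show that each condition fails with probability $o(1)$.

There are at most $2^{(s+1)^2}$ flats. If $k\ge2s/3$ then $D<k/2$, so there are at most $2^{k-1}$ multilinear monomials of degree at most $D$ in $k$ variables. Thus at most $2^{2^{k-1}}+2^{O(k^4)}$ of the $2^{2^k}$ subsets of a $k$-dimensional flat are tame. A union bound gives (G1).

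An affine map $A$ other than the identity moves at least $2^{s-1}$ points. The graph whose edges are the pairs $\{y,Ay\}$ with $y\ne Ay$ therefore contains a forest with $2^{s-2}$ edges. The events that $1_N$ differs at the two ends of these edges are independent, and each has probability $\frac12$. By Hoeffding's inequality, the probability that at most $2^{s-4}$ of them occur is at most $\exp(-2^{s-5})$. There are $2^{s(s+1)}$ affine maps, so (G2) follows.
\end{proof}

The next lemma shows that excluding any one generic matroid is enough to impose all the rules in $\cR$.

\begin{lemma}\label{encode}
For every generic matroid $N$ there is a finite-dimensional vector space $Z$ over $\bF_2$ with the following property. To each tame system $S$ in a space $V$ one can associate a matroid $M(S)\subseteq Z\oplus V$ such that
\begin{enumerate}[(i)]
\item whether $(z,v)\in M(S)$ depends only on $z$ and $\{i:v\in S_i\}$;
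\item if $S$ obeys $\cR$, then $M(S)$ has no affine copy of $N$; and
\item if $\eta<1$ and $|M(S)\Delta M'|\le\eta|V|$, where $M'$ is either a matroid with no copy of $N$ or a set with no affine copy of $N$, then some system $R$ that obeys $\cR$ satisfies $|R_i\Delta S_i|\le\eta|V|$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Labels and placements.} By (G1), we can choose an $(r+1)$-dimensional subspace $K$ of $Y$ that contains both an element of $N$ and a nonzero vector outside $N$. A \emph{label} is a pair consisting of a name in $I$ and a \emph{sign} in $\{0,1\}$. Fix a surjection from $\bF_2^c$ onto the set of labels. Let $H$ be the vector space of pairs $(u,\tau)$, where $u\in K$ and $\tau\colon K\del\{0\}\to\bF_2^c$ is any function. If $u\ne0$, we give $(u,\tau)$ the label encoded by $\tau(u)$. Points with $u=0$ are unlabelled.

A \emph{placement} of a rule $\iota\in\cR$ is a linear injection $\alpha\colon K\to H$, taking nonzero vectors to labelled points, for which there is a linear isomorphism $\theta\colon\bF_2\oplus\bF_2^r\to K$ such that
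\begin{itemize}
\item $\alpha\theta(1,p)$ has name $\iota(p)$ for all $p$, and $\alpha\theta(0,p)$ has name $\top$ for all $p\ne0$, and
\item for $y\in K\del\{0\}$, the sign of $\alpha(y)$ equals $1_N(y)$ if and only if $y\ne\theta(1,0)$.
\end{itemize}

We claim that every rule $\iota\in\cR$ can be placed with $\alpha\theta(1,0)$ equal to any given point $z=(u,\tau)$ of name $\iota(0)$. Choose $y_0\in K\del\{0\}$ so that $1_N(y_0)$ is not the sign of $z$, and choose $\theta$ with $\theta(1,0)=y_0$. The conditions above now prescribe a label for each $y\in K\del\{0\}$, and the label prescribed for $y_0$ is that of $z$. Let $B$ be an automorphism of $K$ with $By_0=u$. For each $y\ne0$, choose a linear map $\rho_y\colon K\to\bF_2^c$ such that $\rho_y(y_0)=\tau(By)$ and $\rho_y(y)$ encodes the label prescribed for $y$. This is possible because $y$ and $y_0$ are either equal or linearly independent. Define
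\[\alpha(x)=(Bx,\tau_x),\quad\text{where }\tau_x(By)=\rho_y(x).\]
Then $\alpha$ is a linear injection with $\alpha(y_0)=z$, and each $\alpha(y)$ has the prescribed label. This proves the claim.

\emph{The matroid.} Let $\alpha_1,\dotsc,\alpha_m$ be all the placements of rules in $\cR$. Let
\[Z=H\oplus Z_1\oplus\dots\oplus Z_m,\]
where each $Z_j$ has dimension $s-r-1$. Extend $\alpha_j$ to a linear isomorphism from $Y$ to $Y_j=\alpha_j(K)\oplus Z_j$. The sets $\alpha_j(Y\del K)=Y_j\del H$ are pairwise disjoint. Define $M=M(S)$ as follows.
\begin{itemize}
\item If $z\in H$ has name $i$, then $1_M(z,v)$ equals the sign of $z$ if and only if $v\in S_i$.
\item If $z=\alpha_j(y)$ with $y\in Y\del K$, then $1_M(z,v)=1_N(y)$.
\item For all other $z$, including $z=0$, we set $1_M(z,v)=0$.
\end{itemize}
Then $M$ is a matroid, and (i) holds.

\emph{Proof of (ii).} Let $\psi=(A,\sigma)\colon Y\to Z\oplus V$ be an affine copy of $N$ in $M$. We will show that $A=\alpha_j$ for some $j$.

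First, $A(Y)$ is contained in $\Omega=H\cup Y_1\cup\dots\cup Y_m$. Indeed, suppose that $Ay\notin\Omega$, and choose $j$ so that the $Z_j$-component of $Ay$ is nonzero. There are linear functionals $f,f'$ on $Z$, both equal to $1$ at $Ay$, such that $f$ depends only on the $Z_j$-component and $f'$ vanishes on $Y_j$. The set $\{f=f'=1\}$ is disjoint from $\Omega$. Its preimage under $A$ is thus a flat of codimension at most $2$ that misses $N$, contrary to (G1).

Let $\bar A$ be the projection of $A$ to $Z_1\oplus\dots\oplus Z_m$, and write $(u,\tau)$ for the $H$-component of $A$. Suppose that $|\bar A(Y)|\le8$. Then there is a flat $L$ of codimension at most $3+(r+1)+c\le s/3$ on which $\bar A$ and $u$ are constant, as is $\tau(u)$ if $u\ne0$. If $\bar A\ne0$ on $L$, then $A(L)\subseteq Y_j\del H$ for some $j$. A point of $Y_j$ is determined by $u$ and its $Z_j$-component, because the nonzero points of $\alpha_j(K)$ are labelled. So $A$ is constant on $L$, and $N\cap L$ is $\varnothing$ or $L$. If $\bar A=0$ on $L$, then the points of $A(L)$ are all unlabelled or all have the same label. In this case $N\cap L$ is empty, or is $\sigma^{-1}(S_i)\cap L$ or its complement for some $i$. In every case $N\cap L$ is tame, contrary to (G1).

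So $\bar A(Y)$ is a flat with at least $16$ points that lies in $Z_1\cup\dots\cup Z_m$. If it contained nonzero points $z$ and $z'$ of different summands, then for any third point $z''$ of the flat, $z+z'+z''$ would have two nonzero components. Hence $\bar A(Y)\subseteq Z_j$ for a single $j$. The set $Y_0=\bar A^{-1}(0)$ has at most $2^s/16$ points. The flat $A^{-1}(Y_j)$ contains $Y\del Y_0$, so it is all of $Y$. Thus $A=\alpha_jA'$ for an affine map $A'\colon Y\to Y$. For $y\notin Y_0$ we have $A'y\notin K$, and so
\[1_N(y)=1_M(\psi(y))=1_N(A'y).\]
By (G2), $A'$ is the identity, and $A=\alpha_j$.

Let $\iota$ and $\theta$ be the rule and isomorphism for this placement, and let $\varphi(p)=\sigma\theta(1,p)$. Since $1_M(\psi(y))=1_N(y)$ on $K$, the condition on signs gives $\varphi(p)\in S_{\iota(p)}$ for $p\ne0$ and $\varphi(0)\notin S_{\iota(0)}$. So $S$ does not obey $\iota$.

\emph{Proof of (iii).} Since $\eta<1$, there is some $v_0$ with $(0,v_0)\notin M'$; if $M'$ is a matroid, take $v_0=0$. In either case $M'$ has no affine copy $\psi$ of $N$ with $\psi(0)=(0,v_0)$. Let $R_i$ be the set of all $v\in V$ such that $1_{M'}(z,v)$ equals the sign of $z$ for every $z\in H$ of name $i$. Every name occurs in $H$, so $R_i\Delta S_i$ is contained in the projection of $M\Delta M'$ to $V$. Thus $|R_i\Delta S_i|\le\eta|V|$.

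We use the following observation twice. Let $j\in[m]$, and let $\sigma$ be an affine map to $V$ from a linear subspace $K_0$ of $Y$. In a uniformly random affine extension of $\sigma$ to $Y$, the value at each $y\notin K_0$ is uniform. As $\alpha_j$ is injective, the expected number of such $y$ with $(\alpha_jy,\sigma y)\in M\Delta M'$ is at most $\eta<1$. So some extension has no such $y$; call it \emph{clean}.

Suppose that $v\notin R_\top$, so that $1_{M'}(z,v)$ is not the sign of $z$ for some $z$ of name $\top$. Take a placement $\alpha_j$ of the constant rule with $\alpha_j(y_0)=z$, where $y_0=\theta(1,0)$. Set $\sigma(0)=v_0$ and $\sigma(y_0)=v$, extend $\sigma$ cleanly, and let $\psi=(\alpha_j,\sigma)$. Then $1_{M'}(\psi(y))=1_N(y)$ for all $y$. For $y\in\{0,y_0\}$ this holds by our choices, and for all other $y$ it holds by cleanness and the definition of $M$, as $S_\top=V$. This contradiction shows that $R_\top=V$, so $R$ is a system.

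Now suppose that an affine map $\varphi$ violates a rule $\iota\in\cR$ in $R$. Then $1_{M'}(z,\varphi(0))$ is not the sign of $z$ for some $z$ of name $\iota(0)$. Take a placement $\alpha_j$ of $\iota$ with $\alpha_j\theta(1,0)=z$. Define an affine map $\sigma$ on $K$ by
\[\sigma\theta(1,p)=\varphi(p),\qquad\sigma\theta(0,p)=v_0+\varphi(p)+\varphi(0),\]
extend it cleanly, and let $\psi=(\alpha_j,\sigma)$. Once more $1_{M'}(\psi(y))=1_N(y)$ for all $y$. At $0$ and $\theta(1,0)$ this holds by the choice of $v_0$ and $z$. For $p\ne0$, it holds at $\theta(1,p)$ because $\varphi(p)\in R_{\iota(p)}$, and at $\theta(0,p)$ because $R_\top=V$. Outside $K$ it holds by cleanness. This is a contradiction, so $R$ obeys $\cR$.
\end{proof}

\section{Removal and Testing}

We can now state the result from which the others follow. It gives two random matroids, one avoiding $N$ and one far from doing so, that look identical on almost every subspace of enormous dimension.

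\begin{theorem}\label{maintech}
Let $N$ be a generic matroid of dimension $s$, let $\eps>0$ be sufficiently small, and let $q=F_{\lfloor s/20\rfloor}(\lceil1/\eps\rceil)$. For all sufficiently large $n$ there are random $n$-dimensional matroids $M^+$ and $M^-$, and a fixed subspace $U$ of $\bF_2^n$ of codimension at least $2q$, such that
\begin{enumerate}[(i)]
\item $M^+$ never has an affine copy of $N$;
\item $M^-$ is always $\eps$-far from avoiding $N$, and every set $M'$ with $|M^-\Delta M'|\le\eps2^n$ has an affine copy of $N$; and
\item for every subspace $\Lambda$ with $\Lambda\cap U=\{0\}$, the sets $M^+\cap\Lambda$ and $M^-\cap\Lambda$ have the same distribution.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Z$ be given by Lemma~\ref{encode}, and let $h$ be the largest integer with $\eps|Z|\le2^{-bh-r-2}$. Since $Z$, $b$ and $r$ depend only on $N$, we have $h=\Theta(\log(1/\eps))$. So $h\ge3$ and $2^{2^h}\ge\lceil1/\eps\rceil$ for small $\eps$. The function $F_{d-1}$ is increasing and satisfies $F_{d-1}(x)\ge2^x$, which gives
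\[T=F_d(h)\ge F_{d-1}\big(2^{2^h}\big)\ge q.\]
For $n>\dim Z+bT$, write $\bF_2^n=Z\oplus V$ with $V$ as in Section~2. The subspace $U=Z\oplus W_T$ has codimension $bT\ge2q$.

Let $g$ be uniformly random among the linear functionals on $V$ that vanish on $W_T$, and fix a functional $g_0$ that does not vanish on $W_T$. Set
\[M^+=M(S^g),\qquad M^-=M(S^{g+g_0}).\]
Since $\eps2^n=\eps|Z||V|\le2^{-bh-r-2}|V|$, properties (i) and (ii) follow from Lemmas~\ref{propagate} and~\ref{encode}.

If $\Lambda\cap U=\{0\}$, then the projection $\Lambda'$ of $\Lambda$ to $V$ meets $W_T$ trivially. Hence the restriction of $g$ to $\Lambda'$ is a uniformly random functional on $\Lambda'$, and so is the restriction of $g+g_0$. By part (i) of the same two lemmas, $M(S^f)\cap\Lambda$ depends only on the restriction of $f$ to $\Lambda'$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main}, \ref{testing} and~\ref{affine}]
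By Lemma~\ref{generic} we may assume that $N$ is generic. Apply Theorem~\ref{maintech}, with $\eps$ small enough that $q\ge s+1$.

Let $M$ be any outcome of $M^-$. By (i) and (iii), the image of every affine copy of $N$ in $M$ spans a subspace that meets $U$ nontrivially. For a uniformly random affine map, this subspace is spanned by $s+1$ independent uniformly random vectors, so it meets $U$ nontrivially with probability at most $2^{s+1-2q}\le2^{-q}$. The same bound holds for a uniformly random linear map. Thus $M$ has at most $2^{-q}2^{sn}$ copies and at most $2^{-q}2^{(s+1)n}$ affine copies of $N$. With (ii), this proves Theorem~\ref{main} and its affine version.

Now consider an algorithm that makes at most $q$ queries, and fix its random choices. Run it on $G^{-1}(M^+)$ or on $G^{-1}(M^-)$, where $G$ is an independent, uniformly random automorphism of $\bF_2^n$. We can generate $G$ as the algorithm runs. Choose in advance a uniformly random linearly independent sequence $v_1,\dotsc,v_q$. Whenever a query lies outside the span of the earlier ones, let its image under $G$ be the next unused $v_i$. All the answers are then determined by this sequence and by $M^\pm\cap\Lambda$, where $\Lambda$ is the span of the sequence.

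The subspace $\Lambda$ is independent of $M^\pm$, and it meets $U$ nontrivially with probability at most $2^{q-2q}<\frac13$. By (iii), the two acceptance probabilities differ by less than $\frac13$, and this remains true after averaging over the choices of the algorithm. By (i) and (ii), they differ by at least $\frac13$ for any $\eps$-tester, in either the linear or the affine sense. This proves Theorem~\ref{testing} and its affine version.
\end{proof}

We have not tried to optimise the constant $20$. The height in the hierarchy comes from the degree of the polynomials in Lemma~\ref{read}, and a pattern of dimension $s$ cannot detect a bound of $s$ or more on the degree of a polynomial. It is therefore natural to ask whether $1/\delta_N(\eps)$ is always bounded by level $O(s)$ of the hierarchy, which would make the level in Theorem~\ref{main} correct up to a constant factor. We leave this open.

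\section*{References}
\newcounter{refs}
\begin{list}{[\arabic{refs}]}
{\usecounter{refs}\setlength{\leftmargin}{10mm}\setlength{\itemsep}{0mm}}

\item\label{alon}
N. Alon, Testing subgraphs in large graphs, Random Structures Algorithms 21 (2002), 359--370.

\item\label{akklr}
N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn, D. Ron, Testing Reed--Muller codes, IEEE Trans. Inform. Theory 51 (2005), 4032--4039.

\item\label{as}
N. Alon, A. Shapira, Every monotone graph property is testable, SIAM J. Comput. 38 (2008), 505--522.

\item\label{bfhhl}
A. Bhattacharyya, E. Fischer, H. Hatami, P. Hatami, S. Lovett, Every locally characterized affine-invariant property is testable, Proc. 45th ACM Symposium on Theory of Computing (2013), 429--436.

\item\label{bgs}
A. Bhattacharyya, E. Grigorescu, A. Shapira, A unified framework for testing linear-invariant properties, Random Structures Algorithms 46 (2015), 232--260.

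\item\label{bx}
A. Bhattacharyya, N. Xie, Lower bounds for testing triangle-freeness in Boolean functions, Comput. Complexity 24 (2015), 65--101.

\item\label{blr}
M. Blum, M. Luby, R. Rubinfeld, Self-testing/correcting with applications to numerical problems, J. Comput. System Sci. 47 (1993), 549--595.

\item\label{fl}
J. Fox, L. M. Lov\'asz, A tight bound for Green's arithmetic triangle removal lemma in vector spaces, Adv. Math. 321 (2017), 287--297.

\item\label{fls}
J. Fox, L. M. Lov\'asz, L. Sauermann, A polynomial bound for the arithmetic $k$-cycle removal lemma in vector spaces, J. Combin. Theory Ser. A 160 (2018), 186--201.

\item\label{ftz}
J. Fox, J. Tidor, Y. Zhao, Induced arithmetic removal: complexity 1 patterns over finite fields, Israel J. Math. 248 (2022), 1--38.

\item\label{green}
B. Green, A Szemer\'edi-type regularity lemma in abelian groups, with applications, Geom. Funct. Anal. 15 (2005), 340--376.

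\item\label{gt}
B. Green, T. Tao, The distribution of polynomials over finite fields, with applications to the Gowers norms, Contrib. Discrete Math. 4 (2009), 1--36.

\item\label{ksv}
D. Kr\'al', O. Serra, L. Vena, A removal lemma for systems of linear equations over finite fields, Israel J. Math. 187 (2012), 193--207.

\item\label{llnn}
H. Liu, S. Luo, P. Nelson, K. Nomoto, Stability and exact Tur\'an numbers for matroids, J. Combin. Theory Ser. B 143 (2020), 29--41.

\item\label{lw}
M. H. L\"ob, S. S. Wainer, Hierarchies of number-theoretic functions I, Arch. Math. Logik Grundlagenforsch. 13 (1970), 39--51.

\item\label{ms}
G. Moshkovitz, A. Shapira, A tight bound for hypergraph regularity, Geom. Funct. Anal. 29 (2019), 1531--1578.

\item\label{openai}
OpenAI, Polynomial removal fails for ordered binary matrices, preprint (2026), {\tt github.com/openai/math}.

\item\label{shapira}
A. Shapira, A proof of Green's conjecture regarding the removal properties of sets of linear equations, J. London Math. Soc. 81 (2010), 355--373.

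\item\label{tz}
J. Tidor, Y. Zhao, Testing linear-invariant properties, SIAM J. Comput. 51 (2022); arXiv:1911.06793.

\item\label{wang}
Z. Wang, A four-by-four obstruction to polynomial removal for ordered binary matrices, arXiv:2610.15370.

\end{list}

\end{document}
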